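# Differentially Algebraic Harmonic Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bundle construction behind the rationality of unitons can be used to decide, in every genus, which harmonic maps into a unitary group satisfy a finite-dimensional system of algebraic differential equations. We show that this happens exactly when the monodromy of the extended solution is virtually abelian. It follows that a closed minimal or constant mean curvature surface of genus at least two in $S^3$ or $\mathbb R^3$ satisfies no algebraic partial differential equation other than the consequences of its mean curvature equation. In particular, no piece of it can be parametrised by classical special functions.

**Contents**

1. Introduction
2. Jumping Lines
3. Moving One Point
4. The Averaging Map
5. Small Loops
6. ODE Type forces Abelian Monodromy
7. The Converse
8. Zeros of the Hopf Differential
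9. Minimal Surfaces in Projective Space
10. Constant Mean Curvature

## 1. Introduction

Let $\Sigma$ be a compact connected Riemann surface. A map $\phi:\Sigma\to U(N)$ is harmonic if the form $A=\frac12\phi^{-1}d\phi=A_zdz+A_{\bar z}d\bar z$ satisfies
$$\partial_{\bar z}A_z+[A_{\bar z},A_z]=0.\tag{1.1}$$
In low genus this equation is in effect finite-dimensional. Harmonic spheres, or unitons, are rational functions [Va], [An]. Minimal and constant mean curvature tori are found by integrating polynomial vector fields and are given by theta functions [PS], [Hi], [Bo], [BFPP].

Closed minimal surfaces of higher genus in $S^3$ have been known since Lawson's work [La], and closed surfaces of constant mean curvature and higher genus in $\mathbb R^3$ since that of Kapouleas [Ka]. It has remained open whether any of them has a finite-dimensional description, or can be written down in terms of known functions. We know of no standard precise form of this question, so we choose a generous one.

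**Definition.** A real-analytic function of $(s,t)$ is *differentially algebraic* if its partial derivatives of all orders generate a field of finite transcendence degree over $\mathbb C$. A map is differentially algebraic if its components are. A harmonic map $\phi$ is *of ODE type* if it is differentially algebraic in the coordinates $(\operatorname{Re}x,\operatorname{Im}x)$, where $x$ is a nonconstant meromorphic function on $\Sigma$.

Neither the choice of $x$ nor that of the coordinate patch matters. Algebraic, elementary, elliptic, theta, hypergeometric and Painlevé functions are all differentially algebraic, and the class is closed under composition, inversion and quadrature (see [Ru]).

Our main result is

**Theorem A.** *A harmonic map $\phi:\Sigma\to U(N)$ is of ODE type if and only if its monodromy group $\mathcal G$ has an abelian subgroup of finite index.*

Here $\mathcal G$ is the group of loops by which the extended solution fails to be single-valued. It is defined in §1.3. For surfaces in three dimensions much more follows.

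**Theorem B.** *Let $M$ be a closed connected immersed surface of constant mean curvature, possibly zero, in $\mathbb R^3$ or $S^3$, with negative Euler characteristic.*

*(a) No open piece of $M$ has a differentially algebraic parametrisation.*

*(b) Write a piece of $M$ as a graph $u(s,t)$, using stereographic coordinates in the case of $S^3$. Then the functions*
$$s,\quad t,\quad \partial_s^ju,\quad \partial_s^j\partial_tu\qquad(j\ge0)\tag{1.2}$$
*are algebraically independent over $\mathbb C$.*

The mean curvature equation expresses every derivative of $u$ in terms of (1.2). So (b) says that $M$ satisfies no further algebraic differential equation of any order. There is no conflict with the loop group constructions of such surfaces in [HHT], which pass through an infinite-dimensional factorisation.

In higher codimension we obtain

**Corollary C.** *A closed connected immersed minimal surface in $S^n$ or $\mathbb{CP}^n$ has an open piece with a differentially algebraic parametrisation if and only if it is isotropic (superminimal) or has Euler characteristic zero.*

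Two special kinds of relation had been excluded before. S. Heller [He] showed that minimal surfaces of higher genus in $S^3$ have nonabelian monodromy, and Fox and Wang [FW] showed that closed immersed surfaces of higher genus and constant mean curvature are not of *linear* finite type. Recently L. Heller and S. Heller [HH], addressing a problem of Hsiang [Hs], proved that Lawson's surfaces $\xi_{k,l}$ with $kl>1$ are not algebraic. This is the order zero case of (b) for those surfaces. Theorem B covers all relations, linear or not, of all orders. We do not treat surfaces in hyperbolic space.

The method starts from Anand's proof of rationality [An, §§12, 14]. There a uniton is continued to complex values of its coordinates by trivialising a bundle on each line of a family, and singularities occur only at jumping lines. Related two-variable constructions appear in [Kr] and [DK]. Theorem A resembles the Morales–Ramis criterion for Hamiltonian systems [MR], though we use no differential Galois theory. The new step is to combine the continuation with Thom's almost laws for unitary groups [Th]. Shrinking iterated commutators go back to Frobenius and Zassenhaus, and Ghys [Gh] used them for groups of diffeomorphisms.

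In §2 we continue $\phi$ to pairs of points of the universal cover. Moving one point by a deck transformation preserves every algebraic differential equation of $\phi$, and for small monodromy it is a small perturbation (§3). We show that the linearised perturbation is essentially injective (§4) and construct many small elements of $\mathcal G$ (§5). These cannot fit into a finite-dimensional family (§6). The proof of Theorem A is completed in §7. After a study of abelian monodromy in §8, we prove Corollary C in §9 and Theorem B in §10.

### 1.3 Extended Solutions

**Theorem 1.4** [Uh]. *If $\phi$ is harmonic, then $\nabla=d+\alpha_\lambda$ is flat for all $\lambda\in\mathbb C^*$, where*
$$\alpha_\lambda=(1-\lambda^{-1})A_z\,dz+(1-\lambda)A_{\bar z}\,d\bar z.\tag{1.5}$$

Let $\tilde\Sigma$ be the universal cover, $\Gamma$ the deck group and $p\in\tilde\Sigma$ a base point. The *extended solution* is the solution of $E^{-1}dE=\alpha_\lambda$ on $\tilde\Sigma$ with $E(p)=I$. It is holomorphic in $\lambda\in\mathbb C^*$ and unitary for $|\lambda|=1$. It equals $I$ at $\lambda=1$ and $\phi(p)^{-1}\phi$ at $\lambda=-1$. We have
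$$E(\gamma z)=\rho(\gamma)E(z),\qquad \gamma\in\Gamma,\tag{1.6}$$
and the *monodromy group* is $\mathcal G=\rho(\Gamma)$. Its elements are holomorphic on $\mathbb C^*$, unitary on $S^1$, and equal to $I$ at $\lambda=\pm1$. A change of base point conjugates $\mathcal G$.

## 2. Jumping Lines

We write $|\cdot|$ for the Hilbert–Schmidt norm. Let $\mathcal W$ be the Banach algebra of matrix loops $a=\sum a_j\lambda^j$ with $\|a\|_{\mathcal W}=\sum|a_j|<\infty$. Let $G$ be the group of invertible elements with value $I$ at $\lambda=1$. Let $G_+$ and $G_-$ consist of those loops in $G$ which, together with their inverses, involve only powers $j\ge0$ and $j\le0$ respectively.

We need the following facts about factorisation [CG].

1. Multiplication $G_-\times G_+\to G$ is biholomorphic onto an open set.
2. A loop $T\in G$ lies in this set if and only if its Toeplitz operator $a\mapsto(Ta)_{\ge0}$ on absolutely convergent power series is invertible.
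3. That operator is Fredholm. Its index is zero when $\det T$ has winding number zero.

Geometrically, $T\in G_-G_+$ means that the bundle on $\mathbb P^1$ with transition matrix $T$ is trivial.

Let $\Omega=\tilde\Sigma\times\tilde\Sigma$, with the conjugate complex structure on the second factor. To $(z,w)\in\Omega$ we attach the bundle on $\mathbb P^1$ with transition matrix $E(w)^{-1}E(z)$. Let $\Theta\subset\Omega$ be the set of jumping lines, where this bundle is not trivial. Since $G_+\cap G_-=\{I\}$, we may define $E(z,w)$ off $\Theta$ by
$$\{E(z,w)\}=E(z)G_+\cap E(w)G_-.\tag{2.1}$$
Clearly $E(z,z)=E(z)$.

**Lemma 2.2.** *The set $\Theta$ is a closed analytic subset of $\Omega$ which misses the diagonal. The map $E:\Omega\setminus\Theta\to G$ is holomorphic.*

*Proof.* Harmonic maps are real analytic. So near a point of the diagonal the coefficients of (1.5) extend holomorphically to a bidisc in $\Omega$, and the extended connection is flat. Integrating it gives a holomorphic extension $\hat E$ of $E$.

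The coefficient $(1-\lambda)A_{\bar z}$ lies in the Lie algebra of $G_+$, so $\hat E(z,w)\in E(z)G_+$. In the same way $\hat E(z,w)\in E(w)G_-$. Hence $\hat E$ is given by (2.1), and the lemma holds near the diagonal.

Near an arbitrary point $(z_1,w_1)$ we therefore have
$$E(z)G_+=E(z,z_1)G_+,\qquad E(w)G_-=E(w_1,w)G_-.$$
The loop $T=E(w_1,w)^{-1}E(z,z_1)$ depends holomorphically on $(z,w)\in\Omega$. Its determinant has winding number zero, by continuity from $E(p)=I$.

Locally, $\Theta$ is thus the set where a holomorphic family of Fredholm operators of index zero is not invertible. Such a set is analytic. Off $\Theta$ we factor $T=T_-T_+$, and $E(z,w)=E(w_1,w)T_-$ is holomorphic. ∎

In particular $\Omega\setminus\Theta$ is connected, and
$$\phi(z,w)=\phi(p)\,E(z,w)|_{\lambda=-1}\tag{2.3}$$
is a holomorphic continuation of $\phi$ to it.

## 3. Moving One Point

For $g\in G$ near $I$ and $(z,w)$ near $(p,p)$, factor
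$$E(z,w)^{-1}g\,E(z,w)=T_-T_+,$$
and put
$$\phi_g(z,w)=\phi(z,w)\,T_-|_{\lambda=-1}.\tag{3.1}$$
This is holomorphic in $(g,z,w)$, and $\phi_I=\phi$.

Let $\mathcal H=L^2(S^1,\mathfrak{gl}_N)$, with norm $\|\cdot\|$. For $\zeta\in\mathcal H$ define a real-analytic function on $\tilde\Sigma$ by
$$\mathcal P\zeta(z)=\int_{S^1}E(z)^{-1}\zeta\,E(z)\,\frac{d\theta}{2\pi},\qquad\lambda=e^{i\theta}.\tag{3.2}$$
Each derivative of $\mathcal P\zeta$ at $p$ is a continuous linear function of $\zeta$.

**Lemma 3.3.**

*(a) If $g=\rho(\gamma)$ is near $I$, then $\phi_g(z,w)=\phi(\gamma z,w)$.*

*(b) Let $\xi=(\lambda-\lambda^{-1})\zeta$ with $\zeta\in\mathcal W$. The derivative of $g\mapsto\phi_g$ at $I$ in the direction $\xi$ restricts to $2\phi\,\mathcal P\zeta$ on the diagonal.*

*Proof.* (a) The loop $E(z,w)T_-=gE(z,w)T_+^{-1}$ lies in $E(w)G_-$. By (1.6) it also lies in $E(\gamma z)G_+$. So it is $E(\gamma z,w)$.

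(b) Write $E^{-1}\zeta E=\sum\eta_j\lambda^j$. The coefficient of $\lambda^j$ in $E^{-1}\xi E$ is $\eta_{j-1}-\eta_{j+1}$. The derivative of $T_-$ is therefore
$$\sum_{j<0}(\eta_{j-1}-\eta_{j+1})(\lambda^j-1).$$
At $\lambda=-1$ this telescopes to $2\eta_0=2\mathcal P\zeta$. ∎

Now we bring in the differential equations.

**Proposition 3.4.** *Suppose $\phi$ is of ODE type. For a suitable base point there is a set $\mathcal X\subset\mathcal H$ with the following properties.*

*(a) For each $\chi\in\mathcal X$, as $g\to I$ in $\mathcal W$ through elements of $\mathcal G$,*
$$\Big\langle\frac{g-I}{\lambda-\lambda^{-1}},\,\chi\Big\rangle=O\big(\|g-I\|_{\mathcal W}^2\big).$$

*(b) The space $\mathcal P(\mathcal X^\perp)$ has finite dimension.*

*Proof.* Consider the entries of all the derivatives $\partial_x^a\partial_{\bar x}^b\phi$. Choose among them a transcendence basis $f=(f_1,\dots,f_d)$ of the field they generate. Each entry $u$ satisfies a polynomial relation
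$$P_u(f,u)=0\tag{3.5}$$
of least positive degree in $u$. The real-analytic function $(\partial P_u/\partial u)(f,u)$ is then not identically zero. There are countably many entries, so we can choose $p$ such that $x$ is a local coordinate at $p$ and none of these functions vanishes there.

The functions $x(z)$ and $\overline{x(w)}$ are coordinates on $\Omega$ away from a proper analytic subset. The diagonal is a maximal totally real submanifold and $\Omega\setminus\Theta$ is connected. By the identity theorem, the derivatives of $\phi(z,w)$ satisfy (3.5) wherever they are defined.

Since $x\circ\gamma=x$, Lemma 3.3(a) now shows that the derivatives of $\phi_g$ at $(p,p)$ satisfy (3.5) for every $g\in\mathcal G$ near $I$.

For a germ $v$ at $p$, write $u[v]$ and $f_i[v]$ for the corresponding derivatives of $v$ at $p$. The linearisation of (3.5) is
$$\ell_u(v)=\frac{\partial P_u}{\partial u}\,u[v]+\sum_i\frac{\partial P_u}{\partial f_i}\,f_i[v],$$
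with coefficients evaluated on $\phi$ at $p$. Define $\chi_u\in\mathcal H$ by $\langle\zeta,\chi_u\rangle=\ell_u(\phi\,\mathcal P\zeta)$, and let $\mathcal X=\{\chi_u\}$.

Substituting $\phi_g$ into the left side of (3.5) gives a holomorphic function of $g$ which vanishes on $\mathcal G$ near $I$. Taylor's formula and Lemma 3.3(b) give (a).

If $\zeta\perp\mathcal X$, the $d$ numbers $f_i[\phi\,\mathcal P\zeta]$ determine the whole Taylor series of $\phi\,\mathcal P\zeta$ at $p$. This gives (b). ∎

## 4. The Averaging Map

**Proposition 4.1.** *If $\zeta\in\mathcal H$ and $\mathcal P\zeta=0$, then $\zeta$ commutes with every element of $\mathcal G$.*

*Proof.* The function $\eta=E^{-1}\zeta E=\sum\eta_j\lambda^j$ satisfies $d\eta=[\eta,\alpha_\lambda]$. In Fourier coefficients,
$$\partial_z\eta_j=[\eta_j-\eta_{j+1},A_z],\qquad \partial_{\bar z}\eta_j=[\eta_j-\eta_{j-1},A_{\bar z}].\tag{4.2}$$
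By hypothesis $\eta_0=0$, so $[\eta_1,A_z]=0$ and $[\eta_{-1},A_{\bar z}]=0$. It follows that $\eta_>=\sum_{j>0}\eta_j\lambda^j$ and $\eta_<=\sum_{j<0}\eta_j\lambda^j$ solve (4.2) separately.

Hence $\eta_>=E^{-1}\zeta_>E$, where $\zeta_>$ is the positive part of $\zeta$. Evaluating at the points $\gamma p$, we see that $\zeta_>$ belongs to
$$\mathcal M=\{a\in H^2:\ g^{-1}ag\in H^2\text{ for all }g\in\mathcal G\},$$
where $H^2\subset\mathcal H$ is the Hardy space.

The space $\mathcal M$ is closed, and $\lambda\mathcal M\subset\mathcal M$. Conjugation by $g\in\mathcal G$ is a unitary automorphism of $\mathcal M$ which commutes with multiplication by $\lambda$. It therefore preserves $\mathcal R=\mathcal M\ominus\lambda\mathcal M$.

An element $a\in\mathcal R$ is orthogonal to $\lambda^ja$ for all $j\ge1$. So $|a(\lambda)|$ is constant almost everywhere. The same holds for $b=g^{-1}ag-a\in\mathcal R$. But
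$$|b(\lambda)|\le2\,|g(\lambda)-I|\,|a(\lambda)|,$$
and $g(1)=I$. Letting $\lambda$ approach $1$ shows that $b=0$.

Since $\bigcap\lambda^j\mathcal M=0$, we have $\mathcal M=\bigoplus_{j\ge0}\lambda^j\mathcal R$. So $\mathcal G$ commutes with all of $\mathcal M$, and in particular with $\zeta_>$. Replacing $\lambda$ by $\lambda^{-1}$ gives the same conclusion for the negative part of $\zeta$. Its constant term is $\eta_0(p)=0$. ∎

## 5. Small Loops

In this section we assume that $\mathcal G$ is not virtually abelian. We use two results from group theory.

**Theorem 5.1** [Ti]. *A subgroup of $GL(N,\mathbb C)$ is virtually solvable or contains a free group of rank two.*

**Theorem 5.2** [Th]. *For every $N$ and $\epsilon>0$ there is a nontrivial element $v$ of the free group on two letters such that $|v(a,b)-I|<\epsilon$ for all $a,b\in U(N)$.*

The uniformity in $a$ and $b$ lets us apply the second theorem to loops.

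**Lemma 5.3.** *The group $\mathcal G$ contains free generators $h,c_0$ of a free group such that $h$, $h^{-1}$ and $c_0$ lie within $1/8$ of $I$ on some annulus $e^{-\delta}\le|\lambda|\le e^\delta$.*

*Proof.* The group $\mathcal G$ is countable and consists of analytic loops. So evaluation at a suitable point of $S^1$ embeds it in $U(N)$. A solvable subgroup of $U(N)$ is virtually abelian, because the identity component of its closure is a torus. By Theorem 5.1, $\mathcal G$ contains a free group $\langle a,b\rangle$.

Take $h=v(a,b)$, with $v$ given by Theorem 5.2 for $\epsilon=1/10$. Let $c_0$ be a conjugate of $h$ in $\langle a,b\rangle$ which does not commute with $h$. Two noncommuting elements of a free group generate a subgroup freely. All three loops lie within $1/10$ of $I$ on $S^1$, and hence within $1/8$ on a thin annulus. ∎

Put $h_n=h^{(-1)^n}$, and define
$$c_{n+1}=h_nc_nh_n^{-1}c_n^{-1},\qquad \xi_k=c_{2k}-I,\qquad \zeta_k=\frac{\xi_k}{\lambda-\lambda^{-1}}.\tag{5.4}$$
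No $c_n$ equals $I$. Indeed, the centraliser of $h$ in $\langle h,c_0\rangle$ is $\langle h\rangle$, which contains neither $c_0$ nor a nontrivial commutator. Let
$$r=\limsup_{k\to\infty}\|\zeta_k\|^{1/k}.$$

**Lemma 5.5.** *We have $0<r<1$, and $\|\xi_k\|_{\mathcal W}=O(r_1^k)$ for every $r_1>r$.*

*Proof.* If $a$ and $b$ lie within $1/8$ of $I$, then
$$|aba^{-1}b^{-1}-I|\le2\,|a-I|\,|b-I|\,(8/7)^2\le\tfrac13|b-I|.$$
So $\xi_k=O(9^{-k})$ on the annulus. The maximum principle gives the same bound for $\zeta_k$. Hence $r\le1/9$.

Cauchy's estimates and the Cauchy–Schwarz inequality now give, for all $m$ and $k$,
$$\|\zeta_k\|_{\mathcal W}\le\sqrt{2m+1}\,\|\zeta_k\|+Ce^{-\delta m}.$$
Take $m$ to be a large multiple of $k$. This proves the bound on $\|\xi_k\|_{\mathcal W}$.

It remains to show that $r>0$. Evaluate everything at a point of $S^1$ where no $c_n$ equals $I$. There $\operatorname{Ad}h-1$ is a nonzero normal operator. Let $\beta$ be the least modulus of a nonzero eigenvalue. Put $y_n=(\operatorname{Ad}h_n-1)c_n$. Then
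$$c_{n+1}=I+y_nc_n^{-1},\qquad |y_n|=|c_{n+1}-I|\ne0,$$
and
$$y_{n+1}=\big((\operatorname{Ad}h_{n+1}-1)y_n\big)\operatorname{Ad}h_{n+1}(c_n^{-1})+y_n\,(\operatorname{Ad}h_{n+1}-1)(c_n^{-1}).$$
The first term has norm at least $\beta|y_n|$, because $y_n$ is orthogonal to the kernel of $\operatorname{Ad}h^{\pm1}-1$. The second has norm at most $|y_n|^2$.

As $y_n\to0$, we get $|y_{n+1}|\ge\frac\beta2|y_n|$ for large $n$. So $\|\xi_k\|_{\mathcal W}$ decays at most exponentially, and the bound just proved forces $r>0$. ∎

Two steps of (5.4) have the linearisation
$$\mathcal L=(\operatorname{Ad}h^{-1}-1)(\operatorname{Ad}h-1).\tag{5.6}$$
This is a bounded nonnegative self-adjoint operator on $\mathcal H$. Fix $r_1>r$ and $\sigma$ with $r_1^2<\sigma<r$. Let $\Pi$ be the spectral projection of $\mathcal L$ for the interval $(\sigma,\infty)$.

**Lemma 5.7.** *There is a nonzero $\psi=\Pi\psi\in\mathcal H$ such that $\zeta_k=\mathcal L^k\psi+O(\sigma^k)$ in $\mathcal H$.*

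*Proof.* On $S^1$ we have $\xi_{k+1}=\mathcal L\xi_k+O(|\xi_k|^2)$, pointwise and uniformly. Thus
$$\zeta_{k+1}=\mathcal L\zeta_k+e_k,\qquad \|e_k\|\le C\|\xi_k\|_{\mathcal W}\|\zeta_k\|=O(r_1^{2k}).$$
On the image of $\Pi$, the operator $\mathcal L$ has an inverse of norm at most $1/\sigma$. So the series
$$\psi=\Pi\zeta_0+\sum_{j\ge0}\mathcal L^{-j-1}\Pi e_j$$
converges, and
$$\mathcal L^k\psi-\Pi\zeta_k=\sum_{j\ge k}\mathcal L^{k-j-1}\Pi e_j=O(r_1^{2k}).$$
On the kernel of $\Pi$, the norm of $\mathcal L$ is at most $\sigma$. So $(1-\Pi)\zeta_k=O(\sigma^k)$. This proves the estimate. If $\psi$ were zero, we would have $r\le\sigma$. ∎

## 6. ODE Type forces Abelian Monodromy

Suppose that $\phi$ is of ODE type and that $\mathcal G$ is not virtually abelian. Choose the base point and $\mathcal X$ as in Proposition 3.4, and then carry out the construction of §5.

Let $\chi\in\mathcal X$. Proposition 3.4(a), applied to the loops $c_{2k}$, gives $\langle\zeta_k,\chi\rangle=O(r_1^{2k})$. By Lemma 5.7,
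$$\langle\mathcal L^k\psi,\chi\rangle=O(\sigma^k).\tag{6.1}$$

The left side is the $k$-th moment of the complex spectral measure $m$ of the pair $(\psi,\chi)$. This measure is carried by $(\sigma,\|\mathcal L\|]$. By (6.1), its Cauchy transform
$$\int\frac{dm(t)}{\mu-t}=\sum_{k\ge0}\langle\mathcal L^k\psi,\chi\rangle\,\mu^{-k-1}$$
continues holomorphically from large $|\mu|$ to all of $|\mu|>\sigma$. Stieltjes inversion gives $m=0$. Hence
$$\mathcal L^k\psi\in\mathcal X^\perp\qquad\text{for all }k\ge0.$$

By Proposition 3.4(b), the functions $\mathcal P(\mathcal L^k\psi)$ are linearly dependent. So $\mathcal P(q(\mathcal L)\psi)=0$ for some nonzero polynomial $q$. By Proposition 4.1, $q(\mathcal L)\psi$ commutes with $h$, and therefore
$$\mathcal L\,q(\mathcal L)\psi=0.$$
Since $\psi=\Pi\psi\ne0$, it follows that $\mathcal L$ has an eigenvalue $\mu>\sigma$ on $\mathcal H$.

But $\mathcal L$ acts pointwise, by an operator $\mathcal L(\lambda)$ which is holomorphic in $\lambda\in\mathbb C^*$ and vanishes at $\lambda=1$. So $\det(\mathcal L(\lambda)-\mu)$ has only finitely many zeros on $S^1$, and $\mu$ cannot be an eigenvalue. This contradiction proves one half of Theorem A.

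## 7. The Converse

Suppose now that $\mathcal G$ is virtually abelian. Passing to a finite unramified cover, we may assume it is abelian. The first step is the usual construction of a polynomial Killing field, as in [PS] and [BFPP].

**Lemma 7.1.** *There is a polynomial $X=\sum X_j\lambda^j$, with real-analytic coefficients $X_j:\Sigma\to\mathfrak{gl}_N$, which commutes with $\nabla$. Its characteristic polynomial is constant on $\Sigma$ and has no repeated roots over $\mathbb C(\lambda)$.*

*Proof.* Put $D=d+\operatorname{ad}A$. Suppose $\eta$ commutes with $\nabla$ for one value of $\lambda$. Then $D_z\eta=\lambda^{-1}[A_z,\eta]$ and $D_{\bar z}\eta=\lambda[A_{\bar z},\eta]$. By (1.1),
$$D_{\bar z}D_z\eta=[A_z,[A_{\bar z},\eta]].$$
This elliptic equation does not involve $\lambda$. Its solutions on $\Sigma$ form a finite-dimensional space.

On that space, $\lambda[\nabla,\eta]=0$ is a linear system with coefficients polynomial in $\lambda$. So for all but finitely many $\lambda_0$, each solution at $\lambda_0$ is the value of a polynomial solution.

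Choose such a $\lambda_0$ on $S^1$. There the monodromy consists of commuting unitary matrices, which commute with some matrix $c$ having distinct eigenvalues. Then $E^{-1}cE$ descends to $\Sigma$, and we extend it to a polynomial solution $X$. The characteristic polynomial is constant because $X=E^{-1}X(p)E$. ∎

### 7.2 A meromorphic frame

Let $V$ be the trivial bundle with holomorphic structure $\bar\partial+A_{\bar z}d\bar z$. Choose an effective divisor $B$ such that $V(B)$ is globally generated and $H^1(V(B))=0$. Let the columns of $S_0$ be generically independent holomorphic sections of $V(B)$. We can solve
$$(\partial_{\bar z}+A_{\bar z})S_j=A_{\bar z}S_{j-1}$$
successively in smooth sections of $V(B)$. The formal series $S=\sum S_j\lambda^j$ then satisfies $\nabla_{\bar z}S=0$.

Put
$$X^0=S^{-1}XS,\qquad a^0=S^{-1}\nabla_xS.$$
Their coefficients are holomorphic off a finite set, by flatness in the case of $a^0$. They grow at most polynomially at that set. So they lie in the field $K_0$ of meromorphic functions on $\Sigma$. The coefficient of $\lambda^{-1}$ in $a^0$ gives
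$$A_x=-S_0\,a^0_{-1}\,S_0^{-1}.\tag{7.3}$$

### 7.4 Closing the system

We work in the field of quotients of real-analytic functions on a small disc. Let $K_1$ be generated over $K_0$ by the entries of the $X_j$. Let $K_2$ be generated over $K_1$ by the entries of $A_x$ and $A_{\bar x}$. By (4.2), the derivatives of elements of $K_1$ lie in $K_2$.

Put $\lambda=\tau^m$, with $m$ chosen so that the characteristic polynomial of $X$ splits over $\mathbb C((\tau))$. For its $i$-th root, choose an eigenvector $s_i$ of $X$ over $K_1((\tau))$ and an eigenvector $t_i$ of $X^0$ over $K_0((\tau))$. The roots are simple, so
$$St_i=y_is_i,\qquad\nabla_xs_i=a_is_i,\qquad\nabla_{\bar x}s_i=b_is_i,\qquad(\partial_x+a^0)t_i=a_i^0t_i.$$
Here $y_i$ is a nonzero scalar Laurent series, and $a_i,b_i,a_i^0\in K_2((\tau))$. Differentiating the first equation gives
$$\partial_xy_i=(a_i^0-a_i)y_i,\qquad\partial_{\bar x}y_i=-b_iy_i.\tag{7.5}$$

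The logarithmic derivatives of $y_i$ have no pole at $\tau=0$. So, for any $n$, (7.5) expresses the derivatives of the first $n$ coefficients of $y_i$ as $K_2$-linear combinations of these same coefficients.

Now $S=(y_1s_1,\dots,y_Ns_N)(t_1,\dots,t_N)^{-1}$. For $n$ large, the entries of $S_0$ therefore lie in the field $F$ generated over $K_1$ by the first $n$ coefficients of the $y_i$. By (7.3), $F$ contains the entries of $A_x$. Its complex conjugate $\bar F$ contains those of $A_{\bar x}=-A_x^*$.

Thus the compositum $F\bar F$ is finitely generated and closed under differentiation. Since $d\phi=2\phi A$, it remains so when we adjoin the entries of $\phi$. Hence $\phi$ is of ODE type, and Theorem A is proved. ∎

## 8. Zeros of the Hopf Differential

Let $\phi:\Sigma\to\mathbb{CP}^n$ be harmonic. We regard it as a line subbundle $L_0$ of $\Sigma\times\mathbb C^{n+1}$, with orthogonal projection $\pi_0$. We also regard it as the harmonic map $2\pi_0-I$ into $U(n+1)$.

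We recall the harmonic sequence [EW], [BW], [Bu]. The line bundle $L_{j+1}$ is spanned by the component of $\partial L_j$ orthogonal to $L_j$, as long as this is not identically zero. The map is *isotropic* if every $L_j$ with $j\ge1$ is orthogonal to $L_0$. For $n=1$ this means holomorphic or antiholomorphic.

Suppose $\phi$ is not isotropic, and let $k\ge2$ be least with $L_k\not\perp L_0$. Then $L_0,\dots,L_{k-1}$ are mutually orthogonal. Put $V_j=L_j$ for $j\le k-2$, and let $V_{k-1}$ be the orthogonal complement of their sum. Then $\partial V_j\subset V_j\oplus V_{j+1}$, with indices modulo $k$. Hence
$$d=D+\Phi-\Phi^*,\qquad\Phi=\sum\Phi_j,\qquad\Phi_j:V_j\to V_{j+1},$$
where $D$ preserves each $V_j$ and $\Phi$ is a $D$-holomorphic $(1,0)$-form.

The *Hopf differential* $Q=\Phi^k|_{L_0}$ is a nonzero holomorphic $k$-differential. It is a rational expression in $\pi_0$ and its derivatives.

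The next result is known for surfaces in three dimensions [He], [FW].

**Proposition 8.1.** *If $\phi$ is not isotropic and $\mathcal G$ is virtually abelian, then $d\phi$ vanishes at every zero of $Q$.*

*Proof.* Pass to a finite unramified cover on which Lemma 7.1 applies. Here $A_zdz=-\Phi_0-\Phi_{k-1}$. Put $\lambda=\nu^k$, and let $U$ act as $1$ on $V_0$ and as $\nu^{2j-k}$ on $V_j$ for $1\le j\le k-1$. Then
$$U^{-1}\nabla U=D+\nu^{-2}\Phi-\nu^2\Phi^*.\tag{8.2}$$

Put $\nu=\tau^m$ for a suitable $m$. The spectral idempotents $e_i$ of $U^{-1}XU$ are then Laurent series in $\tau$ whose coefficients are smooth on all of $\Sigma$. They commute with (8.2), have trace one, and sum to $I$.

Work on a small disc where $Q\ne0$, and let $\omega$ be a $k$-th root of $Q$. Since $\Phi^{k+1}=Q\Phi$ and $\operatorname{tr}\Phi^k=kQ$, the root $\omega$ is a simple eigenvalue of $\Phi$. Its spectral projection is
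$$P=\frac1k\sum_{j=1}^k(\Phi/\omega)^j.\tag{8.3}$$

Split matrices into blocks by $P$ and $I-P$. The operator $\operatorname{ad}\Phi$ is invertible on the off-diagonal blocks. So a formal gauge transformation $I+O(\tau)$, found order by order, makes the $(1,0)$-part of (8.2) block diagonal.

In this gauge the $e_i$ are block diagonal too, since the lowest coefficient of an off-diagonal part would be killed by $\operatorname{ad}\Phi$. The $1\times1$ block of each $e_i$ is $0$ or $1$, and it is $1$ for exactly one $i$. The other block of that $e_i$ is an idempotent of trace zero, so it vanishes.

In the original gauge we therefore have $e_i=P+O(\tau)$. The constant terms of the finitely many $e_i$ are bounded on $\Sigma$. Hence $P$ is uniformly bounded on the set $Q\ne0$.

By (8.3), the component of $P$ from $V_j$ to $V_{j+1}$ is $\Phi_j/(k\omega)$. So $|\Phi|\le C|Q|^{1/k}$. At a zero of $Q$ we get $\Phi=0$, and thus $d\pi_0=[\Phi-\Phi^*,\pi_0]=0$. ∎

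## 9. Minimal Surfaces in Projective Space

A formula for a surface need not use conformal coordinates. The Hopf differential lets us recover them.

**Proposition 9.1.** *Let $\Sigma$ have genus at least two. Let $\phi:\Sigma\to\mathbb{CP}^n$ be harmonic and not isotropic, with $d\phi$ nowhere zero. Then there are no real-analytic local coordinates $(s,t)$ in which both $\pi_0$ and the complex structure of $\Sigma$ are differentially algebraic.*

*Proof.* Suppose there are such coordinates, and let $\vartheta=ds+\mu\,dt$ span the $(1,0)$-forms. The entries of $\pi_0$, the functions $\mu$ and $\bar\mu$, and all their derivatives generate a field $K$ of finite transcendence degree. We have $Q=q\,\vartheta^k$ with $q\in K$.

Let $x$ be a nonconstant meromorphic function on $\Sigma$. The function $(dx)^k/Q$ is meromorphic, hence algebraic over $\mathbb C(x)$. So $dx=y\vartheta$ with $y$ algebraic over $K(x)$.

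Let $K'$ be the algebraic closure of $K(x,\bar x)$ in the field of quotients of real-analytic functions. It has finite transcendence degree and is closed under $\partial_s$ and $\partial_t$. The operators $\partial_x$ and $\partial_{\bar x}$ are $K'$-linear combinations of these. Hence $\phi$ is of ODE type.

By Theorem A, $\mathcal G$ is virtually abelian. But $Q$ has a zero because the genus is at least two, and Proposition 8.1 gives $d\phi=0$ there. This is a contradiction. ∎

*Proof of Corollary C.* The totally geodesic immersion $S^n\to\mathbb{RP}^n\subset\mathbb{CP}^n$ is algebraic with algebraic local inverses, so it suffices to treat $\mathbb{CP}^n$. Pass to the orientation cover if necessary. The surface is then a conformal harmonic immersion $\phi:\Sigma\to\mathbb{CP}^n$.

If $\phi$ is isotropic, it is a member of the harmonic sequence of a holomorphic curve [EW]. So $\pi_0$ is algebraic in $x$ and $\bar x$. If $\Sigma$ is a torus, then $\mathcal G$ is abelian and Theorem A gives a differentially algebraic parametrisation.

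In the remaining case $Q\ne0$ and $\Sigma$ is not a torus, so its genus is at least two. The complex structure is algebraic in the first derivatives of any parametrisation. By Proposition 9.1, no parametrisation is differentially algebraic. ∎

## 10. Constant Mean Curvature

*Proof of Theorem B(a).* Pass to the orientation cover if necessary. Let $f$ be the immersion, $\nu$ its unit normal and $H$ its mean curvature. In $\mathbb R^3$ we have $H\ne0$, since $M$ is closed, and we put $\mathbf n=\nu$. In $S^3$, regarded as the unit quaternions, we put $\mathbf n=f^{-1}\nu$. In both cases $\mathbf n:\Sigma\to S^2=\mathbb{CP}^1$ is harmonic [RV].

Identify $T\Sigma$ with $\mathbf n^\perp$ by $df$ or $f^{-1}df$. Then
$$d\mathbf n=-(\mathcal S+\epsilon J),$$
where $\mathcal S$ is the shape operator and $J$ is rotation through a right angle. Here $\epsilon=0$ in $\mathbb R^3$ and $\epsilon=\pm1$ in $S^3$. The complex-linear part $-(H+\epsilon J)$ is invertible, so $d\mathbf n$ is nowhere zero.

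If $\mathbf n$ were holomorphic or antiholomorphic, it would be an unbranched covering of $S^2$. This is impossible in genus at least two. So $\mathbf n$ is not isotropic.

In a differentially algebraic parametrisation of $f$, both $\mathbf n$ and the complex structure would be differentially algebraic. This contradicts Proposition 9.1. ∎

*Proof of Theorem B(b).* The graph satisfies an elliptic equation
$$a\,u_{ss}+2b\,u_{st}+c\,u_{tt}=e,\qquad ac>b^2,\tag{10.1}$$
whose coefficients are real algebraic functions of $s,t,u,u_s,u_t$.

Let $K_m$ be the field of quotients of real-valued analytic functions which are algebraic over $s$, $t$ and the derivatives of $u$ of order at most $m$. Differentiation maps $K_m$ into $K_{m+1}$. Since $c\ne0$, the derivatives of (10.1) show that, for $m\geq 1$, $K_m$ is algebraic over $K_{m-1}(\partial_s^mu,\partial_s^{m-1}\partial_tu)$.

Suppose the functions (1.2) are algebraically dependent. They are real, so we may take the relation to be real. Let $m$ be the least order at which a relation occurs. If $m=0$, then $u$ is algebraic, contrary to (a).

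If $m\ge1$, choose a nonzero polynomial $P$ over $K_{m-1}$, of least total degree, such that
$$P(\partial_s^mu,\ \partial_s^{m-1}\partial_tu)=0.$$
Let $P_1$ and $P_2$ be its partial derivatives, evaluated on the same two functions. By minimality they are not both zero.

Put
$$Y_0=\partial_s^{m+1}u,\qquad Y_1=\partial_s^m\partial_tu,\qquad Y_2=\partial_s^{m-1}\partial_t^2u.$$
Differentiate the relation with respect to $s$ and to $t$, and apply $\partial_s^{m-1}$ to (10.1). This shows that
$$P_1Y_0+P_2Y_1,\qquad P_1Y_1+P_2Y_2,\qquad aY_0+2bY_1+cY_2$$
all lie in $K_m$. The determinant of this linear system is
$$cP_1^2-2bP_1P_2+aP_2^2,$$
which is not zero, by ellipticity and because $P_1$ and $P_2$ are real.

Hence $Y_0,Y_1\in K_m$, and $K_{m+1}=K_m$. So $K_m$ is closed under differentiation and $u$ is differentially algebraic. This again contradicts (a). ∎

## References

[An] C. K. Anand, *Uniton bundles*, arXiv:dg-ga/9508011.

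[BFPP] F. E. Burstall, D. Ferus, F. Pedit, U. Pinkall, *Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras*, Ann. of Math. 138 (1993).

[Bo] A. I. Bobenko, *All constant mean curvature tori in $R^3$, $S^3$, $H^3$ in terms of theta-functions*, Math. Ann. 290 (1991).

[Bu] F. E. Burstall, *Harmonic tori in spheres and complex projective spaces*, J. London Math. Soc. 52 (1995).

[BW] F. E. Burstall, J. C. Wood, *The construction of harmonic maps into complex Grassmannians*, J. Differential Geom. 23 (1986).

[CG] K. Clancey, I. Gohberg, *Factorization of Matrix Functions and Singular Integral Operators*, Birkhäuser, 1981.

[DK] J. Dorfmeister, S.-P. Kobayashi, *Coarse classification of constant mean curvature cylinders*, Trans. Amer. Math. Soc. 359 (2007).

[EW] J. Eells, J. C. Wood, *Harmonic maps from surfaces to complex projective spaces*, Adv. Math. 49 (1983).

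[FW] D. Fox, J. S. Wang, *Conservation laws for surfaces of constant mean curvature in 3-dimensional space forms*, arXiv:1309.6606.

[Gh] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).

[He] S. Heller, *Higher genus minimal surfaces in $S^3$ and stable bundles*, J. Reine Angew. Math. 685 (2013).

[HH] L. Heller, S. Heller, *Non-algebraicity of the Lawson surfaces $\xi_{k,l}$*, arXiv:2610.16853.

[HHT] L. Heller, S. Heller, M. Traizet, *Complete families of embedded high genus CMC surfaces in the 3-sphere*, arXiv:2108.10214.

[Hi] N. J. Hitchin, *Harmonic maps from a 2-torus to the 3-sphere*, J. Differential Geom. 31 (1990).

[Hs] W.-Y. Hsiang, *Remarks on closed minimal submanifolds in the standard Riemannian m-sphere*, J. Differential Geom. 1 (1967).

[Ka] N. Kapouleas, *Compact constant mean curvature surfaces in Euclidean three-space*, J. Differential Geom. 33 (1991).

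[Kr] I. M. Krichever, *An analogue of d'Alembert's formula for the equations of a principal chiral field and the sine-Gordon equation*, Soviet Math. Dokl. 22 (1980).

[La] H. B. Lawson, *Complete minimal surfaces in $S^3$*, Ann. of Math. 92 (1970).

[MR] J. J. Morales-Ruiz, J.-P. Ramis, *Galoisian obstructions to integrability of Hamiltonian systems*, Methods Appl. Anal. 8 (2001).

[PS] U. Pinkall, I. Sterling, *On the classification of constant mean curvature tori*, Ann. of Math. 130 (1989).

[Ru] L. A. Rubel, *A survey of transcendentally transcendental functions*, Amer. Math. Monthly 96 (1989).

[RV] E. A. Ruh, J. Vilms, *The tension field of the Gauss map*, Trans. Amer. Math. Soc. 149 (1970).

[Th] A. Thom, *Convergent sequences in discrete groups*, Canad. Math. Bull. 56 (2013).

[Ti] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).

[Uh] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989).

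[Va] G. Valli, *Interpolation theory, loop groups and instantons*, J. Reine Angew. Math. 446 (1994).
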